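\documentclass[11pt]{amsart}
\usepackage{enumerate,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{MRes}{Main Result}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{EP}{Extension Problem}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inn}[1]{\langle#1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[The Tukia--V\"ais\"al\"a extension in Hilbert space]{The Tukia--V\"ais\"al\"a extension theorem\\ in Hilbert space}
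\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every quasisymmetric homeomorphism of an infinite-dimensional Hilbert space $E$ extends to a quasisymmetric homeomorphism of $E\times\R$. The extension is bi-Lipschitz in the hyperbolic metric, with constants that depend only on the distortion function. The construction also shows that the closed unit ball of $E$ is bi-Lipschitz equivalent to the unit sphere. In finite dimensions we confirm the expectation of Kovalev and Onninen that some quasiconformal mappings are not compositions of bi-Lipschitz and delta-monotone mappings.
\end{abstract}

\maketitle

\section{Introduction}

\begin{EP}
Let $E$ be a real Hilbert space. Is every quasisymmetric homeomorphism of $E$ the restriction of a quasisymmetric homeomorphism of $E\times\R$?
\end{EP}

\begin{definition}
Let $\eta$ be a homeomorphism of $[0,\infty)$. A homeomorphism $f$ of $E$ onto itself is \emph{$\eta$-quasisymmetric} if
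\[
\abs{x_1-x}\le\lambda\abs{x_2-x}\quad\text{implies}\quad
\abs{f(x_1)-f(x)}\le\eta(\lambda)\abs{f(x_2)-f(x)}.
\]
\end{definition}

For $E=\R^n$, $n\ge2$, these are the quasiconformal mappings, up to orientation. The product $f\times\id$ is quasisymmetric only when $f$ is bi-Lipschitz, so it does not solve the problem. In finite dimensions the answer is affirmative. This is due to
\begin{itemize}
\item Beurling and Ahlfors \cite{BA} when $\dim E=1$,
\item Ahlfors \cite{Ah} when $\dim E=2$,
\item Carleson \cite{Ca} when $\dim E=3$, and
\item Tukia and V\"ais\"al\"a \cite{TV} for every finite dimension.
\end{itemize}

The proof in \cite{TV} chooses local models from a finite family and joins them by Sullivan's deformation theorem \cite{Su}. It needs finite dimension throughout. The finite family comes from compactness, the number of rounds of gluing grows with the dimension, and Sullivan's theorem rests on closed hyperbolic manifolds. Kovalev and Onninen \cite{KO} avoided these tools for the delta-monotone mappings of $\R^n$, which they extended by a Gaussian integral. Their method also handles compositions of delta-monotone and bi-Lipschitz mappings. We show in \S\ref{remarks} that such compositions do not exhaust the quasiconformal mappings.

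The infinite-dimensional theory was developed by V\"ais\"al\"a \cite{Va}. To our knowledge the Extension Problem has remained open in that setting.

\begin{MRes}
The Extension Problem has an affirmative answer in every infinite-dimensional Hilbert space.
\end{MRes}

From now on $E$ is infinite-dimensional; it need not be separable. Let $\HH=E\times(0,\infty)$ carry the hyperbolic metric $\abs{dz}/t$, where $z=(x,t)$. The precise statement is as follows.

\begin{theorem}\label{Thm}
Let $f\colon E\to E$ be $\eta$-quasisymmetric. There is an $\eta_1$-quasisymmetric homeomorphism $F$ of $E\times\R$ such that $F(x,0)=(f(x),0)$, and $F$ maps $\HH$ onto itself and is $L$-bi-Lipschitz in the hyperbolic metric. Both $\eta_1$ and $L$ depend only on $\eta$.
\end{theorem}

Theorem~\ref{Thm} follows from a statement about quasi-isometries. Let $Z$ be $\HH$ or $E$, with distance $d$, and let $A\ge1$. We call $\varphi\colon Z\to Z$ an \emph{$A$-quasi-isometry} if there is $\psi\colon Z\to Z$ such that both mappings take points at distance at most $1$ to points at distance at most $A$, and both $\psi\circ\varphi$ and $\varphi\circ\psi$ move every point by at most $A$.

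\begin{theorem}\label{QI}
Let $Z$ be $\HH$ or $E$. Every $A$-quasi-isometry of $Z$ lies within distance $L$ of an $L$-bi-Lipschitz homeomorphism of $Z$, where $L$ depends only on $A$.
\end{theorem}

Let $S$ be the unit sphere of a second copy $V$ of $E$. The homeomorphism in Theorem~\ref{QI} is a composition
\begin{equation}\label{scheme}
Z\xrightarrow{\ \Theta\ }Z\times S\xrightarrow{\ G\ }Z\times S\xrightarrow{\ \Theta^{-1}\ }Z.
\end{equation}
The middle mapping $G$ uses the factor $S$ to store the information that the quasi-isometry loses at small scales. The mapping $\Theta$ is universal.

\begin{theorem}\label{absorb}
Let $Z$ be $\HH$ or $E$. There is a $C$-bi-Lipschitz homeomorphism $\Theta\colon Z\to Z\times S$ such that $d(z,z')\le C$ whenever $\Theta(z)=(z',\sigma)$. The constant $C$ is absolute. If $Z=\HH$, then $z$ and $z'$ have the same height.
\end{theorem}

The scheme \eqref{scheme} is modelled on the classification of Hilbert manifolds, in which $M$ is identified with $M\times E$; see \cite{AS,EE}. Those identifications carry no uniform estimates. To obtain estimates we use the bounded factor $S$ in place of $E$. We also borrow Klee's trick \cite{Kl}, Pe{\l}czy\'nski's decomposition method \cite{Pe}, the parallel transport mapping \cite{TT}, and Mazur's proof of the Schoenflies theorem \cite{Ma}, which Gehring \cite{Ge} adapted to quasiconformal mappings.

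Theorem~\ref{absorb} also bears on the Lipschitz classification of balls and spheres, a problem discussed in \cite[Chapter 9]{BL}.

\begin{corollary}\label{ball}
There is a bi-Lipschitz homeomorphism of the closed half-space $E\times[0,\infty)$ onto $E\times V$ that sends $(x,0)$ to $(x,0)$. The closed unit ball of $E$ is bi-Lipschitz equivalent to $S$.
\end{corollary}

\section{Preliminaries}

Hilbert spaces whose orthonormal bases have the same cardinality are isometric. We use this freely for $E$, $V$, $E\times\R$ and $\ell_2(E)$. The sphere $S$ has the metric induced from $V$, and $e\in S$ is a fixed point of reference. Products of metric spaces have the $\ell_2$ metric.

A mapping is \emph{locally $L$-Lipschitz} if it is $L$-Lipschitz in some neighborhood of every point. If its domain is a finite product of copies of $E$, $\HH$ and $S$, then it is $2L$-Lipschitz, because any two points are joined by a path whose length is at most twice their distance.

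The space $\HH$ is complete and geodesic, and
\[
\sinh\frac{d(z,z')}{2}=\frac{\abs{z-z'}}{2\sqrt{tt'}},\qquad z=(x,t),\quad z'=(x',t').
\]
If $d(z,z')\le R$, it follows that $t'\approx t$ and $\abs{z-z'}\approx t\,d(z,z')$, with constants depending only on $R$. Also, a positive lower bound for $d(z,z')$ is quantitatively equivalent to one for $\abs{z-z'}/\max\{t,t'\}$.

We need two known results.

\begin{lemma}\label{Kirsz}
Let $Z$ be $\HH$ or $E$, and let $L\ge1$. Every $L$-Lipschitz mapping from a subset of $Z$ into $Z$ has an $L$-Lipschitz extension to $Z$.
\end{lemma}

For $E$ this is Kirszbraun's theorem. For $\HH$ it is a case of \cite[Theorem A]{LS}, which extends $1$-Lipschitz mappings from subsets of a geodesic space of curvature $\ge-1$ into a complete $\mathrm{CAT}(-1)$ space. Indeed, $(\HH,Ld)$ has constant curvature $-L^{-2}\ge-1$.

\begin{lemma}\label{contr}
There is a mapping $(\tau,\sigma)\mapsto c_\tau(\sigma)$ from $[0,1]\times S$ to $S$, Lipschitz with an absolute constant, such that $c_0\equiv e$ and $c_1=\id$.
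\end{lemma}

This is due to Nowak \cite{No} and, for all infinite-dimensional normed spaces, to Benyamini and Sternfeld \cite{BS}. To see that the constant is absolute, write $V=\ell_2\times V_1$ with $e\in\ell_2$, and extend the contraction of the sphere of $\ell_2$ by $(v_0,v_1)\mapsto(\abs{v_0}c_\tau(v_0/\abs{v_0}),v_1)$. This deforms $S$ into the hemisphere centered at $e$, which contracts along meridians.

For an $\eta$-quasisymmetric $f$ we set, as in \cite{TV},
\[
\tau_f(x,t)=\sup_{\abs{h}\le t}\abs{f(x+h)-f(x)},\qquad \hat f(x,t)=(f(x),\tau_f(x,t)).
\]
The definition of quasisymmetry gives
\begin{gather}
\tau_f(x,\lambda t)\le\eta(\lambda)\,\tau_f(x,t),\qquad \lambda>0,\label{tau1}\\
\abs{f(x')-f(x)}\le\tau_f(x,\abs{x'-x})\le\eta(1)\abs{f(x')-f(x)}.\label{tau2}
\end{gather}
Suppose that $\abs{x-x'}\le Rt$ and $t/R\le t'\le Rt$. Then $\tau_f(x',t')\le2\tau_f(x,2Rt)$. By \eqref{tau1} and symmetry,
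\begin{equation}\label{tau3}
\tau_f(x',t')\approx\tau_f(x,t),
\end{equation}
with constants depending only on $\eta$ and $R$.

\begin{lemma}\label{hat}
The mapping $\hat f\colon\HH\to\HH$ is an $A$-quasi-isometry, where $A$ depends only on $\eta$.
\end{lemma}

\begin{proof}
If $d(z,z')\le1$, then \eqref{tau1}--\eqref{tau3} give $\tau_f(z')\approx\tau_f(z)$ and $\abs{f(x')-f(x)}\lesssim\tau_f(z)$. Hence $d(\hat f(z),\hat f(z'))\le C(\eta)$. The same holds for $g=f^{-1}$, which is quasisymmetric with a function determined by $\eta$.

Let $\abs{h}=t$ and $r=\abs{f(x+h)-f(x)}$. By \eqref{tau2} we have $r\approx\tau_f(x,t)$ and $\tau_g(f(x),r)\approx t$. Thus $\hat g(\hat f(x,t))=(x,t')$ with $t'\approx t$. The composition $\hat f\circ\hat g$ is treated in the same way.
\end{proof}

\section{Products with Hilbert space and with its sphere}

The next lemma turns an equivalence of products with $V$ into an equivalence of products with $S$. Its proof is Mazur's infinite repetition with a parameter. The usual argument shrinks the repeated pieces to a point, which would destroy the estimates here. We instead use the fact that $S$ contains infinitely many well-separated caps of the same size.

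\begin{lemma}\label{swindle}
Let $M,N$ be metric spaces, let $\varphi\colon M\to N$ be any mapping, and let $\Phi\colon M\times V\to N\times V$ be a homeomorphism. Suppose that a nondecreasing function $\omega\colon[1,\infty)\to[1,\infty)$ has the following property. If $\Phi(z,v)=(z',v')$ and $\min\{\abs{v},\abs{v'}\}\le R$, then
\begin{enumerate}[(i)]
\item $\max\{\abs{v},\abs{v'}\}\le\omega(R)$ and $d(z',\varphi(z))\le\omega(R)$;
\item $\Phi$ is $\omega(R)$-Lipschitz near $(z,v)$, and $\Phi^{-1}$ is $\omega(R)$-Lipschitz near $(z',v')$.
\end{enumerate}
Then there is a homeomorphism $G\colon M\times S\to N\times S$ such that $G$ and $G^{-1}$ are locally $L$-Lipschitz, and $d(z',\varphi(z))\le L$ whenever $G(z,\sigma)=(z',\sigma')$. The constant $L$ depends only on $\omega$.
\end{lemma}

\begin{proof}
Put $\M=M\times S$ and $\N=N\times S$. Homeomorphisms of $S$ act on $\M$ and $\N$ through the second factor. By stereographic projection we identify $S$ with $W\cup\{\infty\}$, where $W=V\times\R$. Call a subset of $\M$ or $\N$ \emph{bounded} if its projection to $S$ is a bounded subset of $W$. The homeomorphism
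\[
\Psi=\Phi\times\id_\R\colon M\times W\to N\times W
\]
and its inverse take closed bounded sets to closed bounded sets.

\smallskip
\emph{Step 1: three homeomorphisms of $S$.} Let $\rho=\omega(1)+1$ and $p=(0,4\rho)\in W$. Write $\bar B$ for closed balls in $W$. Since $\Psi$ preserves the last coordinate,
\begin{equation}\label{incl}
\Psi(M\times\bar B(p,1))\subset N\times\bar B(p,\rho),\qquad
N\times\bar B(0,1)\subset\Psi(M\times\bar B(0,\rho)).
\end{equation}
With the convention $\abs{\infty}=\infty$, consider the caps
\[
P=\{\abs{w}\ge8\rho\}\subset\tilde P=\{\abs{w}>7\rho\},\qquad
P'=\{\abs{w}\le\rho\}\subset\tilde P'=\{\abs{w}<2\rho\},
\]
and $O=S\setminus\bar B(p,1/2)$. The caps $\tilde P$, $\tilde P'$ and $\bar B(p,\rho)$ are pairwise disjoint. We claim that $S$ has bi-Lipschitz homeomorphisms $\gamma$, $U$, $g$ such that
\begin{enumerate}[(a)]
\item $\gamma=\id$ on $\bar B(p,\rho)$ and $\gamma(0)=\infty$;
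\item the sets $U^k(O)$, $k\in\Z$, have mutual distances at least $c>0$;
\item $g=U$ on every $U^k(\tilde P)$, and $g=\id$ on every $U^k(\tilde P')$.
\end{enumerate}
The number $c$ and the bi-Lipschitz constants of $\gamma$, $g$ and all $U^k$ depend only on $\rho$.

The inversion $\iota$ in $\partial\bar B(p,\rho)$ sends $\infty$ to $p$ and $0$ to a point $p'$ with $\abs{p'-p}=\rho/4$. The mapping $j(w)=w+(1-\abs{w-p}/\rho)_+(p'-p)$ is bi-Lipschitz, sends $p$ to $p'$, and is the identity outside the open ball. So $\gamma=\iota\circ j^{-1}\circ\iota$ satisfies (a).

For (b) and (c), regard $S$ as the unit sphere of $V_1\times\R$, with last coordinate $s$. Write $V_1=L^2(-\pi,\pi)\times V_2$, where the first factor consists of complex-valued functions and the measure is normalized. Let $a\in V_1$ be the constant function $1$. Choose a M\"obius transformation that takes $\{\abs{w}>4\rho\}$ to $\{s>0\}$ and $p$ to $(-a,0)$. Follow it by a M\"obius dilation of $S$ with repelling point $(-a,0)$ and attracting point $(a,0)$; such a dilation preserves $\{s>0\}$. We obtain a M\"obius transformation $\mu$ and $\varepsilon=\varepsilon(\rho)>0$ such that $\mu(O)$ lies within distance $1/2$ of $(a,0)$, and
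\[
\mu(\tilde P)\subset\{s\ge\varepsilon\},\qquad \mu(\tilde P')\subset\{s\le-\varepsilon\}.
\]
For $\theta\in\R$ let $U_\theta$ multiply functions of $u\in(-\pi,\pi)$ by $e^{i\theta u}$ and act trivially on $V_2\times\R$. These isometries depend on $\theta$ in a Lipschitz way, and the vectors $U_ka$, $k\in\Z$, are orthonormal. Let $\lambda$ be the continuous function that equals $0$ on $(-\infty,-\varepsilon]$, equals $1$ on $[\varepsilon,\infty)$, and is affine in between. Put $g_0(v,s)=U_{\lambda(s)}(v,s)$. Then $U=\mu^{-1}U_1\mu$ and $g=\mu^{-1}g_0\mu$ satisfy (b) and (c).

\smallskip
\emph{Step 2: two surgeries that cancel.} The set
\[
Q=\N\setminus\Psi(M\times(S\setminus\tilde P))
\]
is open in $\N$. The \emph{first surgery} removes $M\times P$ from $\M$ and attaches $Q$ along the open collar $M\times(\tilde P\setminus P)$ by means of $\Psi$. The open sets $\Psi(M\times(S\setminus P))$ and $Q$ cover $\N$, and their intersection is the image of the collar. Therefore the result of the first surgery is $\N$.

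Next, $\beta=\Psi^{-1}\circ\gamma$ is a homeomorphism of $N\times(S\setminus\{0\})$ onto $M\times W$. By \eqref{incl} it is defined on the open set $\Omega=\N\setminus\Psi(M\times P')$, and $\gamma(\Omega)$ is bounded. Consequently
\[
Q'=\M\setminus\beta\big(\N\setminus\Psi(M\times\tilde P')\big)
\]
is open in $\M$. The \emph{second surgery} removes $M\times P'$ and attaches $Q'$ along the collar $M\times(\tilde P'\setminus P')$ by means of $h=\beta\circ\Psi$.

If both surgeries are performed, the result is $\Omega$ with $Q'$ attached. The open sets $\beta(\Omega)$ and $Q'$ cover $\M$, and their intersection is the image of the second collar under $h$. So the result is $\M$. The homeomorphism $H$ that realizes this equals $h$ on $M\times(S\setminus(P\cup P'))$, equals $\beta$ on $Q$, and is the inclusion on $Q'$. By \eqref{incl} and (a),
\begin{equation}\label{flat}
H=\id\quad\text{on }M\times\bar B(p,1).
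\end{equation}

\smallskip
\emph{Step 3: infinite repetition.} Given $I,J\subset\Z$, we form a space $\M_{I,J}$. Remove from $\M$ the sets $M\times U^k(P)$ for $k\in I$ and the sets $M\times U^k(P')$ for $k\in J$. What remains is open, by (b); call it the main chart. For each $k\in I$ attach a copy of $Q$ by means of $\Psi\circ U^{-k}$, and for each $k\in J$ attach a copy of $Q'$ by means of $h\circ U^{-k}$. The main chart and these copies form an open cover of $\M_{I,J}$. There are homeomorphisms
\begin{align}
\M_{I,J}&\cong\M_{I\setminus K,\,J\setminus K}\qquad\text{for }K\subset I\cap J,\label{cancel}\\
\M_{I,J}&\cong\M_{I+1,\,J}.\label{shift}
\end{align}

To see \eqref{cancel}, regard $Q$ and $Q'$ as lying over $O$. By \eqref{flat}, $H$ maps the part of $\M_{\{0\},\{0\}}$ over $O$ onto $M\times O$, and it is the identity over a neighborhood of $\partial O$. Use the conjugate of $H$ by $U^k$ over $U^k(O)$ for $k\in K$, and the identity elsewhere. By (b) these pieces fit together to a homeomorphism.

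For \eqref{shift}, use $g$ on the main chart, send the $k$th copy of $Q$ identically to the $(k+1)$st, and keep each copy of $Q'$ fixed. By (c) this respects the attaching maps.

Let $I_0=\{0,1,2,\dots\}$ and $I_1=\{1,2,\dots\}$. We define $G$ as the composition
\[
\M=\M_{\varnothing,\varnothing}\cong\M_{I_1,I_1}\cong\M_{I_0,I_1}\cong\M_{\{0\},\varnothing}\cong\N .
\]

\smallskip
\emph{Step 4: estimates.} Each chart is an open subset of $\M$ or $\N$. Near any point, the four homeomorphisms above, their inverses, and the changes of chart are compositions of a bounded number of the mappings $\Psi^{\pm1}$, $\gamma^{\pm1}$, $g^{\pm1}$ and $U^k$. The mappings $\Psi^{\pm1}$ are applied only at points whose $W$-coordinate is bounded in terms of $\omega$. Hence $G$ and $G^{-1}$ are locally $L$-Lipschitz.

Finally, label $(z,\sigma)\in\M$ by $\varphi(z)$ and $(z',\sigma')\in\N$ by $z'$. Homeomorphisms of $S$ preserve labels. By (i), each application of $\Psi^{\pm1}$ moves the label a bounded distance in $N$. This gives $d(z',\varphi(z))\le L$.
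\end{proof}

\section{Holonomy and absorption of the sphere}

All constants in this section are absolute. We first split off a sphere from $\HH$. The construction uses the parallel transport mapping, which for a compact Lie group is a Riemannian submersion from a Hilbert space onto the group \cite{TT}.

\begin{lemma}\label{split}
Let $Z$ be $\HH$ or $E$. There are a subset $X\subset Z$ and a $C$-bi-Lipschitz homeomorphism $\Lambda\colon X\times S\to Z$ such that $d(\Lambda(z,\sigma),z)\le C$. If $Z=\HH$, then $\Lambda(z,\sigma)$ and $z$ have the same height.
\end{lemma}

\begin{proof}
Let $\g$ be the Hilbert space of skew-adjoint Hilbert--Schmidt operators on $V$. We write $\abs{\cdot}$ for its norm and $\norm{\cdot}$ for the operator norm. Counting dimensions, we may identify $E$ with the space of measurable functions $x\colon(0,\infty)\to\g$ such that
\[
\abs{x}_E^2=\int_0^\infty\abs{x(s)}^2s^3\,ds<\infty.
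\]
By the Cauchy--Schwarz inequality, $\int_s^\infty\abs{x(u)}\,du\le\abs{x}_E/s$. Thus the problem
\[
R'(s)=R(s)x(s),\qquad R(\infty)=I,
\]
has a unique solution $R_x$, and its values are orthogonal operators on $V$. Since $(R_xR_y^{-1})'=R_x(x-y)R_y^{-1}$, we have
\begin{equation}\label{RLip}
\norm{R_x(s)-R_y(s)}\le\abs{x-y}_E/s.
\end{equation}

We define $q\colon\HH\to S$ with the help of Lemma~\ref{contr}. For $2^j\le t\le2^{j+1}$, $j\in\Z$, put
\[
q(x,t)=R_x(2^{j+1})\,c_\tau\big(R_x(2^{j+1})^{-1}R_x(2^j)e\big),\qquad \tau=j+1-\log_2t.
\]
At $t=2^j$ both applicable formulas give $R_x(2^j)e$, so $q$ is well defined. By \eqref{RLip},
\begin{equation}\label{qLip}
\abs{q(x,t)-q(x',t')}\le C\,\frac{\abs{x-x'}_E+\abs{t-t'}}{t},\qquad t/2\le t'\le2t.
\end{equation}

Next we lift rotations of $S$ through $q$. Fix a smooth function $\chi$ with $\chi=1$ on $(0,2]$ and $\chi=0$ on $[3,\infty)$. For $\xi\in\g$ and $t>0$ define $T_t^\xi\colon E\to E$ by
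\[
(T_t^\xi x)(s)=x(s)+t^{-1}\chi'(s/t)\,R_x(s)^{-1}\xi R_x(s).
\]
Differentiation shows that
\begin{equation}\label{gauge}
R_{T^\xi_tx}(s)=\exp(\chi(s/t)\xi)\,R_x(s).
\end{equation}
Since $R_x$ determines $x$, the inverse of $T_t^\xi$ is $T_t^{-\xi}$. Let $T^\xi(x,t)=(T_t^\xi x,t)$. The definition of $q(x,t)$ involves $R_x(s)$ only for $s\le2t$. Therefore \eqref{gauge} yields
\begin{equation}\label{equiv}
q(T^\xi z)=\exp(\xi)\,q(z).
\end{equation}

The function $s\mapsto t^{-1}\chi'(s/t)$ is supported in $[2t,3t]$. Its norm in $L^2(s^3\,ds)$ is $Ct$, and the norm of its $t$-derivative is a constant. Conjugation by orthogonal operators preserves the norm of $\g$, and \eqref{RLip} gives
\[
\abs{R_x(s)^{-1}\xi R_x(s)-R_{x'}(s)^{-1}\xi R_{x'}(s)}\le2\abs{\xi}\,\abs{x-x'}_E/s .
\]
Hence, for $\abs{\xi},\abs{\xi'}\le2$ and $t/2\le t'\le2t$,
\begin{equation}\label{TLip}
\begin{split}
\abs{T_t^\xi x-x}_E&\le Ct,\\
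\abs{T_t^\xi x-T_{t'}^{\xi'}x'}_E&\le C\big(\abs{x-x'}_E+\abs{t-t'}+t\abs{\xi-\xi'}\big).
\end{split}
\end{equation}

For $a,b\in S$ with $\abs{a-b}\le1$, let $\theta$ be the angle between $a$ and $b$, and define $\xi(a,b)\in\g$ by
\[
\xi(a,b)v=\frac{\theta}{\sin\theta}\big(\inn{v,a}b-\inn{v,b}a\big).
\]
Then $\exp(\xi(a,b))a=b$ and $\abs{\xi(a,b)}\le2$. Moreover $\xi(a,b)$ is Lipschitz in $(a,b)$, because $\theta/\sin\theta$ is a smooth function of $\inn{a,b}$. Let $m$ be an integer not less than the Lipschitz constant in Lemma~\ref{contr}. For $\sigma\in S$ put
\[
\xi_k(\sigma)=\xi\big(c_{(k-1)/m}(\sigma),c_{k/m}(\sigma)\big),\qquad
T_\sigma=T^{\xi_m(\sigma)}\circ\dots\circ T^{\xi_1(\sigma)}.
\]
By \eqref{equiv} we have $q\circ T_\sigma=O_\sigma\circ q$, where $O_\sigma$ is an orthogonal operator with $O_\sigma e=\sigma$. So the homeomorphism $T_\sigma$ maps $X=q^{-1}(e)$ onto $q^{-1}(\sigma)$. It follows that $\Lambda(z,\sigma)=T_\sigma z$ is a bijection of $X\times S$ onto $\HH$, with inverse
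\[
\Lambda^{-1}(z)=\big(T_{q(z)}^{-1}z,\ q(z)\big).
\]
By \eqref{qLip} and \eqref{TLip}, the mapping $q$ is locally $C$-Lipschitz on $\HH$, and $(z,\sigma)\mapsto T_\sigma^{\pm1}z$ are locally $C$-Lipschitz on $\HH\times S$. Hence these mappings are Lipschitz, and so are $\Lambda$ and $\Lambda^{-1}$. The displacement bound is the first inequality in \eqref{TLip}.

For $Z=E$, restrict the construction to the level $t=1$. There \eqref{qLip} and \eqref{TLip} are Lipschitz estimates in the norm of $E$.
\end{proof}

\begin{lemma}\label{square}
There is a $C$-bi-Lipschitz homeomorphism $\kappa\colon S\to S\times S$.
\end{lemma}

\begin{proof}
In this proof $\cong$ denotes bi-Lipschitz equivalence. By Lemma~\ref{split} we have $V\cong X\times S$ for some $X$. Choose base points in $X$ and $S$ that correspond to $0\in V$. For a pointed metric space $(Y,y_0)$, let $\ell_2(Y)$ be the space of sequences $(y_k)_{k\ge1}$ with $\sum d(y_k,y_0)^2<\infty$, equipped with the $\ell_2$ metric. Applying the equivalence in each coordinate, we obtain
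\[
V\cong\ell_2(V)\cong\ell_2(S)\times\ell_2(X)\cong S\times\ell_2(S)\times\ell_2(X)\cong S\times V.
\]
The resulting bi-Lipschitz homeomorphism $\Phi\colon V\to S\times V$ preserves base points. It satisfies the hypotheses of Lemma~\ref{swindle} with $M$ a single point, $N=S$, and $\omega(R)=CR$. That lemma provides $\kappa$.
\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem~\ref{absorb}]
Let $\Theta$ be the composition
\[
Z\xrightarrow{\ \Lambda^{-1}\ }X\times S\xrightarrow{\ \id\times\kappa\ }X\times S\times S\xrightarrow{\ \Lambda\times\id\ }Z\times S .
\]
It is bi-Lipschitz by Lemmas~\ref{split} and~\ref{square}. If $\Theta(z)=(z',\sigma)$, then $z$ and $z'$ lie within bounded distance of the same point of $X$. When $Z=\HH$, both have the height of that point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{QI}]
Let $\varphi_0$ be an $A$-quasi-isometry, and let $\psi_0$ be its companion from the definition. Subdividing geodesics, we find that $d(\varphi_0(z),\varphi_0(z'))\le A(d(z,z')+1)$. So $\varphi_0$ is $2A$-Lipschitz on a maximal $1$-separated subset of $Z$. By Lemma~\ref{Kirsz} this restriction has a $2A$-Lipschitz extension $\varphi$, which lies within distance $3A$ of $\varphi_0$. We obtain $\psi$ from $\psi_0$ in the same way. Then
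\begin{equation}\label{qinv}
d(\psi(\varphi(z)),z)\le10A^2,\qquad d(\varphi(\psi(z)),z)\le10A^2.
\end{equation}

If $Z=E$, identify $V$ with $E$ and let $\oplus,\ominus$ be addition and subtraction. If $Z=\HH$, identify $V$ with $E\times\R$ and put
\[
(x,t)\oplus(y,u)=(x+ty,\,t\exp u),\qquad (x',t')\ominus(x,t)=\Big(\frac{x'-x}{t},\,\log\frac{t'}{t}\Big).
\]
In both cases $z'=z\oplus v$ is equivalent to $v=z'\ominus z$. A bound on $\abs{v}$ is quantitatively equivalent to a bound on $d(z,z')$. Where these quantities are at most $R$, differentiation shows that both operations are locally $C(R)$-Lipschitz in their two arguments jointly.

Following Klee \cite{Kl}, define $\Phi\colon Z\times V\to Z\times V$ by $\Phi(z,v)=(z',v')$, where
\[
z'=\varphi(z)\oplus v,\qquad v'=z\ominus\psi(z').
\]
This is a homeomorphism. Its inverse is given by
\[
z=\psi(z')\oplus v',\qquad v=z'\ominus\varphi(z).
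\]
By \eqref{qinv} and the Lipschitz bounds for $\varphi$ and $\psi$, each of the four quantities
\[
\abs{v},\qquad d(z',\varphi(z)),\qquad d(z,\psi(z')),\qquad\abs{v'}
\]
is bounded in terms of $A$ and any one of the others. Hence $\Phi$ satisfies the hypotheses of Lemma~\ref{swindle} with $M=N=Z$ and with $\omega$ depending only on $A$.

Let $G$ be the resulting homeomorphism of $Z\times S$, and let $F=\Theta^{-1}\circ G\circ\Theta$. Then $F$ is a bi-Lipschitz homeomorphism of $Z$, with a constant depending only on $A$. If $\Theta(z)=(z_1,\sigma_1)$ and $G(z_1,\sigma_1)=(z_2,\sigma_2)$, then
\[
d(F(z),\varphi(z))\le d(F(z),z_2)+d(z_2,\varphi(z_1))+2A\,d(z_1,z)\le C(A).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm}]
Implicit constants depend only on $\eta$, and we write $\tau=\tau_f$. By Lemma~\ref{hat} and Theorem~\ref{QI}, there is an $L$-bi-Lipschitz homeomorphism $F$ of $\HH$ within distance $L$ of $\hat f$. Set $F(x,0)=(f(x),0)$ and extend $F$ to the lower half-space by reflection. This gives a bijection of $E\times\R$. If $F(x,t)=(y,s)$, then $s$ and $t$ have the same sign, and
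\begin{equation}\label{near}
\abs{s}\approx\tau(x,\abs{t}),\qquad\abs{y-f(x)}\lesssim\abs{s}.
\end{equation}
Let $z=(x,t)$ and $z'=(x',t')$ be distinct points, with images $(y,s)$ and $(y',s')$. We claim that
\begin{equation}\label{two}
\abs{F(z)-F(z')}\approx\frac r\rho\,\tau(x,\rho),\qquad r=\abs{z-z'},\quad\rho=\max\{r,\abs{t}\}.
\end{equation}

Suppose first that $r\le\abs{t}/2$. The two points lie in the same open half-space, at hyperbolic distance comparable to $r/\abs{t}$. So do their images. Hence $\abs{F(z)-F(z')}\approx\abs{s}r/\abs{t}$, and \eqref{two} follows from \eqref{near}.

Now let $r>\abs{t}/2$. Then $\rho\approx r$ and $\abs{t'}<3r$. We have
\begin{equation}\label{far}
\abs{F(z)-F(z')}\gtrsim\abs{s}+\abs{s'}.
\end{equation}
Indeed, this is clear unless $z$ and $z'$ lie in the same open half-space. In that case their hyperbolic distance is bounded below, and the same is true of their images. From \eqref{near}, \eqref{far} and \eqref{tau2} we get
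\[
\begin{split}
\abs{F(z)-F(z')}&\approx\abs{f(x)-f(x')}+\abs{s}+\abs{s'}\\
&\approx\tau(x,\abs{x-x'})+\tau(x,\abs{t})+\tau(x',\abs{t'}).
\end{split}
\]
The three radii are at most $3r$, and one of them is at least $r/3$. By \eqref{tau3} the sum is comparable to $\tau(x,r)$. This proves \eqref{two}.

Finally, take points $z_1,z_2\ne z$ at distances $r_1=\lambda r_2$ and $r_2$ from $z$. Let $\rho_i=\max\{r_i,\abs{t}\}$. The ratio $\mu=\rho_1/\rho_2$ lies between $\lambda$ and $1$. By \eqref{two} and \eqref{tau1},
\[
\frac{\abs{F(z_1)-F(z)}}{\abs{F(z_2)-F(z)}}\lesssim\frac\lambda\mu\,\eta(\mu)\le\lambda\eta(\lambda)+\eta(\sqrt\lambda)+\eta(1)\sqrt\lambda .
\]
For $\lambda<1$ the last step follows by considering $\mu\le\sqrt\lambda$ and $\mu\ge\sqrt\lambda$ separately. A bijection that satisfies this inequality is a homeomorphism, so $F$ is $\eta_1$-quasisymmetric.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ball}]
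Let $\Theta(x,t)=((y,t),\sigma)$ be as in Theorem~\ref{absorb}, so that $\abs{y-x}\le Ct$. Put $\Xi(x,t)=(y,t\sigma)$ for $t>0$, and $\Xi(x,0)=(x,0)$. This is a bijection of $E\times[0,\infty)$ onto $E\times V$.

If $\abs{z-z'}\le t/2$ and $t>0$, the Lipschitz bound for $\Theta$ gives
\[
\abs{y-y'}+\abs{t-t'}+t\abs{\sigma-\sigma'}\le C\abs{z-z'}.
\]
Otherwise $t+t'\le5\abs{z-z'}$, and $\abs{\Xi(z)-\Xi(z')}\le\abs{x-x'}+C(t+t')$. Thus $\Xi$ is Lipschitz. The same two cases, with $\abs{\Xi(z)-\Xi(z')}$ in place of $\abs{z-z'}$, show that $\Xi^{-1}$ is Lipschitz.

Since $\Xi(0)=0$, the mapping $\Xi$ is also bi-Lipschitz for the chordal metric $\abs{z-z'}(1+\abs{z}^2)^{-1/2}(1+\abs{z'}^2)^{-1/2}$. Adding the point at infinity, we obtain a bi-Lipschitz homeomorphism of a closed hemisphere onto a sphere. The hemisphere is bi-Lipschitz equivalent to the closed unit ball.
\end{proof}

\section{Concluding remarks}\label{remarks}

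A mapping $g\colon\R^n\to\R^n$ is \emph{delta-monotone} if there is $\delta>0$ such that
\[
\inn{g(x)-g(y),x-y}\ge\delta\abs{g(x)-g(y)}\abs{x-y}\qquad\text{for all }x,y.
\]
A nonconstant delta-monotone mapping is a quasisymmetric homeomorphism \cite[Theorem 6]{Ko}, and its inverse is again delta-monotone. Call a mapping \emph{decomposable} if it is a finite composition of such mappings and bi-Lipschitz homeomorphisms. Kovalev and Onninen \cite[\S5]{KO} asked which quasiconformal mappings are decomposable, and expected that not all of them are. We do not have a characterization, but we can confirm their expectation.

\begin{proposition}
For every $n\ge2$ there is a quasiconformal mapping of $\R^n$ that is not decomposable.
\end{proposition}

\begin{proof}
Say that $\Gamma\subset\R^n$ \emph{nearly contains segments} if for each $\varepsilon>0$ there is a nondegenerate segment $I$ all of whose points are within $\varepsilon\abs{I}$ of $\Gamma$. Sets without this property appear in \cite{KMW}. We show that the property passes from $\Gamma$ to $g(\Gamma)$ when $g$ is bi-Lipschitz or nonconstant and delta-monotone. Let $g$ be $\eta$-quasisymmetric.

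Let $I=[a,b]$ be any segment, and rescale the target so that $\abs{g(a)-g(b)}=1$. The arc $g(I)$ has a $B$-bi-Lipschitz parametrization $\gamma\colon[0,1]\to g(I)$, where $B$ depends only on $g$. In the delta-monotone case this holds because the orthogonal projection onto the direction of $I$ is $\delta^{-1}$-bi-Lipschitz on $g(I)$.

Fix $\varepsilon\in(0,1)$ and an integer $m\ge B/\varepsilon$. We use the standard martingale proof of quantitative differentiation. Let $\gamma_k$ be the piecewise affine interpolant of $\gamma$ at the multiples of $m^{-k}$. The functions $\gamma_{k+1}'-\gamma_k'$ are orthogonal in $L^2(0,1)$, and $\abs{\gamma_k'}\le B$. So $\norm{\gamma_{k+1}'-\gamma_k'}_{L^2}\le\varepsilon$ for some $k\le B^2/\varepsilon^2$. On one of the intervals $J$ of the $k$th grid we then have
\[
\abs{\gamma_{k+1}-\gamma_k}\le\varepsilon\abs{J},\qquad\abs{\gamma-\gamma_{k+1}}\le B\abs{J}/m\le\varepsilon\abs{J}.
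\]
The segment $I'=\gamma_k(J)$ therefore lies within $2B\varepsilon\abs{I'}$ of $g(I)$. Its length is at least $\ell=B^{-1}m^{-B^2/\varepsilon^2}$, a number independent of $I$.

Choose $\varepsilon'$ with $B\eta(2\varepsilon')\le\varepsilon\ell$, and choose $I$ within $\varepsilon'\abs{I}$ of $\Gamma$. Each point of $I$ is at distance at least $\abs{I}/2$ from one endpoint, so by quasisymmetry $g(I)$ lies within $B\eta(2\varepsilon')$ of $g(\Gamma)$. Hence $I'$ lies within $(2B+1)\varepsilon\abs{I'}$ of $g(\Gamma)$, as required.

It follows that the image of a line under a decomposable mapping nearly contains segments. On the other hand, the von Koch construction gives an embedding $f\colon\R\to\R^2$ with $\abs{f(s)-f(s')}\approx\abs{s-s'}^\theta$, where $\theta=\log3/\log4$; see \cite{Tu1}. It extends to a quasiconformal mapping of $\R^2$ by \cite{Tu2}, and then to one of $\R^n$ by \cite{TV}. Suppose that a segment $I$ lies within $\abs{I}/N$ of $f(\R)$, where $N\ge4$ is an integer. Then there are $s_0,\dots,s_N\in\R$ with $\abs{f(s_i)-f(s_{i-1})}\le3\abs{I}/N$ and $\abs{f(s_N)-f(s_0)}\ge\abs{I}/2$. The triangle inequality in $\R$ gives $1\lesssim N^{1-1/\theta}$, which bounds $N$. So $f(\R)$ does not nearly contain segments.
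\end{proof}

The proof of Theorem~\ref{Thm} uses no compactness, and its constants are the same for all infinite-dimensional Hilbert spaces. It says nothing about $\R^n$, however, since a finite-dimensional space cannot absorb a sphere. We leave the following question open.

\begin{question}
Does every $\eta$-quasisymmetric homeomorphism of $\R^n$ have an $\eta_1$-quasisymmetric extension to $\R^{n+1}$, with $\eta_1$ depending on $\eta$ but not on $n$?
\end{question}

\end{document}
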